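\documentclass[leqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{quest}[teo]{Question}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\fuj}{\mathscr{C}}
\newcommand{\mero}{\dashrightarrow}
\newcommand{\Ga}{\Gamma}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title{Limit maps of flows and rationality}
\author{Claude}
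\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective manifold of dimension $n$ with a holomorphic vector
field whose zero set is non-empty and has dimension $k$. We prove that $X$ is
birational to a product $W\times\PP^{n-k}$. For $k=0$ this is Carrell's
rationality conjecture, which we establish for all manifolds in the Fujiki
class $\fuj$. We study the flow through the limits of its graphs and of its
orbits in cycle space. We then count the orbits with an additive invariant
that ignores affine lines and retains the birational type.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$, and let $v$
be a holomorphic vector field on $X$ whose zero set $Z$ is not empty. Set
$k:=\dim Z$. If $X$ is K\"ahler, a small zero set has strong consequences.
Howard \cite{howard} showed that a projective $X$ carries no non-zero
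holomorphic $p$-forms with $p>k$. Carrell and Lieberman \cite{cl} showed that
$h^{p,q}(X)=0$ for $|p-q|>k$. When $X$ is projective and the flow of $v$ is
Zariski dense in an algebraic torus, Howard's theorem has a geometric
explanation: by the work of Bia{\l}ynicki-Birula \cite{bb}, $X$ is birational
to the product of a component of $Z$ and a projective space.

In general the flow also has a unipotent part. Then $Z$ may be singular and
the action cannot be linearized near it. By a theorem of Matsumura
\cite{matsumura} one can still split off a single factor $\PP^1$, provided
$v\neq0$. This leads to the following problem.

\begin{quest}\label{que}
Is a projective $X$ always birational to $W\times\PP^{n-k}$ for some $W$? In
particular, is a compact K\"ahler manifold rational if it has a vector field
whose zero set is finite and non-empty?
\end{quest}

The positive answer to the second question is known as Carrell's conjecture.
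For surfaces see \cite{chk}. In higher dimension the problem was studied by
Lieberman \cite{lieberman-rat}, and further special cases are due to Konarski
and to Hwang. In a preprint, Hu \cite{hu} has proposed a proof for projective
$X$ and $k=0$, based on the finite volume flows of Harvey and Lawson. We have
not checked that argument, we know of no published version, and we do not use
it. For $0<k<n-1$ we know of no earlier answer that covers unipotent flows.

To include non-algebraic manifolds we use the method of Biliotti and Ghigi \cite{bg}, which builds
on \cite{fujiki,lieberman-chow}. They regard automorphisms of a manifold in
the Fujiki class $\fuj$ as cycles in $X\times X$. A divergent sequence then has
a limit cycle, and one component of this cycle is the graph of a meromorphic
map with values in a fixed point set. We apply this to the one-parameter
groups attached to $v$, on $X$ and on each invariant subvariety. The limit map
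marks a point at infinity on every orbit, and this allows us to decompose the
complement of the fixed set of a unipotent flow into families of affine lines.
Counting modulo these lines gives a positive answer to Question \ref{que} (see \S\ref{zeros},
especially Theorems \ref{formula} and \ref{general}).

\begin{teo}\label{main1}
Let $X$ be a projective manifold of dimension $n$ with a holomorphic vector
field whose zero set is non-empty and has dimension $k$. Then $X$ is
birational to $W\times\PP^{n-k}$ for some projective manifold $W$ of
dimension $k$.
\end{teo}

\begin{teo}\label{main2}
Let $X$ be a compact connected complex manifold in the class $\fuj$, for
instance a K\"ahler one. If $X$ has a holomorphic vector field whose zero set
is finite and non-empty, then $X$ is bimeromorphic to $\PP^n$.
\end{teo}

Both theorems also hold for the common zeros of a nilpotent Lie algebra of
vector fields. The exponent $n-k$ is optimal and smoothness cannot be dropped,
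see Remarks \ref{sharp} and \ref{singular}.

In \S\ref{limits} we study the limit maps. For projective varieties the two
structure theorems proved there go back to Rosenlicht \cite{rosenlicht} and
Bia{\l}ynicki-Birula \cite{bb}. In the class $\fuj$ they are close to results
of Fujiki \cite{fujiki,fujiki-fixed}, see also \cite{cs}. We give proofs
because we need them in a precise form.

In \S\ref{counting} we discard the affine lines. Comparing $X$ with its fixed
set by counting orbits is an old idea \cite{bb-fixed}. Combined with the
theorem of Larsen and Lunts \cite{ll}, it shows that a projective manifold with
a unipotent flow having one fixed point is \emph{stably} rational. This is
weaker than being rational \cite{bcss}. The point of our proof is that the
count only involves spaces of dimension at most $n$, and that in this range the
Larsen--Lunts invariant can be refined so as to record the birational type
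itself. The construction follows Bittner \cite{bittner}. In the algebraic
setting the refined invariant is implicit in the work of Kontsevich and
Tschinkel \cite{kt}, Nicaise and Ottem \cite{no} and Burke \cite{burke}. What
is new here, as far as we know, is its application to vector fields.

Finally, in \S\ref{zeros} we prove a formula that expresses the birational
type of $X$ in terms of $Z$, and we deduce the theorems above.

\section{Notation and preliminaries}

Complex spaces are reduced. A \emph{variety} is an irreducible compact complex
space and a \emph{manifold} is a smooth variety. A manifold is in the class
$\fuj$ if it is a meromorphic image of a compact K\"ahler manifold. The closed
sets of the Zariski topology of a compact complex space are its analytic
subsets. They satisfy the descending chain condition. The word \emph{general}
refers to a dense Zariski open set. We write $C_e(X)$ for the Barlet space of
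compact $e$-cycles of $X$ \cite{barlet}, and $\PP(E)$ for the bundle of lines
in a holomorphic vector bundle $E$.

\begin{defin}
A \emph{piece} is a Zariski locally closed subset $U$ of a compact complex
space. An \emph{isomorphism} of pieces is a biholomorphism $U\to U'$ whose
graph has analytic closure in $\overline{U}\times\overline{U'}$.
\end{defin}

The closure of a piece is analytic. It follows from Remmert's proper mapping
theorem that isomorphisms of pieces can be composed, and that they restrict to
isomorphisms between Zariski locally closed subsets.

We will use the following three results. The first collects resolution of
singularities (see \cite{bm}) and two standard consequences of Hironaka's
flattening theorem \cite{hironaka}. For part (3) one also uses the morphism
from Douady space to cycle space \cite{barlet}.

\begin{teo}\label{hir}
Let $V$ be a variety.
\begin{enumerate}
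\item There is a modification $M\to V$, with $M$ a manifold, which is an
isomorphism over $V_\reg$. Given a meromorphic map $h$ from $V$ to a compact
space, there is a modification by a manifold on which $h$ becomes holomorphic,
and which is an isomorphism over the smooth points where $h$ is already
holomorphic.
\item If $\EE$ is a coherent sheaf on $V$, there is a modification
$\rho:M\to V$, with $M$ a manifold, such that $\rho^*\EE$ is locally free
modulo torsion.
\item Let $X$ be a compact complex space and $R\subset V\times X$ a subvariety
that maps onto $V$, with general fibre of dimension $e$. There is a meromorphic
map $q:V\mero C_e(X)$ such that $q(x)$ is the reduced fibre $R_x$ for
general $x$.
\end{enumerate}
\end{teo}

\begin{teo}[Weak factorization, {\cite[Thm.~0.3.1]{akmw}}]\label{wf}
Let $Y\mero Y'$ be a bimeromorphic map of manifolds which is an isomorphism on
a Zariski open set $U$. Then it is a composition of blow-ups and blow-downs of
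manifolds, with smooth centres disjoint from $U$.
\end{teo}

The third result comes from the compactification of $\Aut^0(X)$ by limits of
graphs. See \cite[Prop.~2.2 and Thm.~5.5]{fujiki} and the account in
\cite[\S4]{bg}.

\begin{teo}[Fujiki]\label{fujiki}
Let $X\in\fuj$ and let $L$ be the identity component of the kernel of
$\Aut^0(X)\to\Aut^0(\Alb X)$. Then $L$ is a linear algebraic group. If $L^*$ is
a projective compactification of $L$, the graph of the action $L\times X\to X$
has analytic closure in $L^*\times X\times X$.
\end{teo}

Over a non-algebraic base a projective bundle need not be bimeromorphic to a
product. We therefore use a slightly coarser relation.

\begin{defin}
We denote by $\approx$ the equivalence relation on manifolds generated by
bimeromorphic equivalence and by the relations
$\PP(E)\approx Y\times\PP^{r-1}$, where $E$ is a vector bundle of rank $r\geq1$
on a manifold $Y$.
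\end{defin}

Equivalent manifolds have the same dimension.

\begin{lemma}\label{similar}
Assume that $M\approx M'$.
\begin{enumerate}
\item For every $m$ we have $M\times\PP^m\approx M'\times\PP^m$.
\item If $M$ is Moishezon, then $M'$ is bimeromorphic to $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
It is enough to consider the generating relations, and both statements are
clear for bimeromorphic equivalence. For (1), note that $\PP(E)\times\PP^m$ is
the projectivization of the pull-back of $E$ to $Y\times\PP^m$. For (2), if
either $\PP(E)$ or $Y\times\PP^{r-1}$ is Moishezon, so is its image $Y$. The
pull-back of $E$ to a projective modification of $Y$ is algebraic, hence
trivial on a Zariski open set. So $\PP(E)$ and $Y\times\PP^{r-1}$ are
bimeromorphic.
\end{proof}

\begin{defin}
A piece is \emph{ruled by affine lines} if it is isomorphic to
$\PP(E)|_{Y^0}-\Sigma$. Here $E$ is a vector bundle of rank $2$ on a manifold
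$Y$, $Y^0\subset Y$ is a dense Zariski open set, and $\Sigma$ is a Zariski
closed subset of $\PP(E)|_{Y^0}$ that maps isomorphically onto $Y^0$.
\end{defin}

\begin{lemma}\label{ruled}
Let $\pi:M\to Y$ be a surjective holomorphic map of manifolds with general
fibre $\PP^1$. Let $D\subset M$ be a reduced hypersurface that meets the
general fibre in exactly one point. Then $M\approx Y\times\PP^1$. Moreover
$\pi^{-1}(Y^0)-D$ is ruled by affine lines for every sufficiently small dense
Zariski open set $Y^0\subset Y$.
\end{lemma}
\begin{proof}
By generic smoothness we may assume that over $Y^0$ the map $\pi$ is a
submersion with fibres $\PP^1$ and $D\to Y$ is biholomorphic. Then $\OO(D)$ has
degree one on these fibres. By Grauert's theorems $\EE:=\pi_*\OO(D)$ is
coherent, and on $Y^0$ it is locally free of rank $2$ and commutes with base
change. Let $P:=\operatorname{Proj}\operatorname{Sym}\EE$. The evaluation
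$\pi^*\EE\to\OO(D)$ defines a meromorphic map $M\mero P$, which is an
isomorphism over $Y^0$.

Choose $\rho:Y'\to Y$ as in Theorem \ref{hir} (2), and let $E$ be the dual of
$\rho^*\EE$ modulo torsion. Shrink $Y^0$ so that $\rho$ is an isomorphism over
it. The natural holomorphic map $\PP(E)\to P$ is then an isomorphism over
$Y^0$. Hence $\pi^{-1}(Y^0)$ and $\PP(E)|_{Y^0}$ are isomorphic pieces over
$Y^0$. Both assertions follow.
\end{proof}

\section{Limit maps for one-parameter groups}\label{limits}

In this section $H$ is either the additive group $\C$ or the multiplicative
group $\C^*$. We regard $H$ as an open subset of $\PP^1$. Set $o:=\infty$ in
the first case and $o:=0$ in the second. The fixed set of a group $G$ acting on
$V$ is denoted by $V^G$.

A holomorphic action of $H$ on a compact complex space $V$ is
\emph{meromorphic} if its graph
\[
\Ga:=\{(t,x,t\cdot x)\}\subset H\times V\times V
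\]
has analytic closure $\Gb$ in $\PP^1\times V\times V$. Since $\Ga$ is closed in
$H\times V\times V$, it is exactly the part of $\Gb$ lying over $H$. The fibre
of $\Gb$ over $o$ is the support of the limit of the graphs of the maps
$x\mapsto t\cdot x$.

The restriction of a meromorphic action to an invariant analytic subset $A$ is
meromorphic, because its graph is the piece $\Gb\cap(H\times A\times V)$. The
lift of a meromorphic action on a manifold to the blow-up of an invariant
submanifold is also meromorphic, since dominant meromorphic maps can be
composed.

The next proposition is the version of \cite[\S3]{bg} that we need. We allow
$V$ to be singular.

\begin{prop}\label{limit}
Let $H$ act meromorphically on a variety $V$.
\begin{enumerate}
\item For every $x\in V$ the orbit map extends to a holomorphic map
$\gamma_x:\PP^1\to V$. The point $f(x):=\gamma_x(o)$ lies in $V^H$.
\item There is a dense Zariski open set $\Omega\subset V_\reg$ such that
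$(t,x)\mapsto\gamma_x(t)$ is holomorphic on $\PP^1\times\Omega$, with graph
$\Gb\cap(\PP^1\times\Omega\times V)$. The map $f|_\Omega$ extends to a
meromorphic map $V\mero V$.
\item If $H=\C$, every point outside $V^H$ has trivial stabilizer.
\end{enumerate}
\end{prop}
\begin{proof}
The graph of the orbit map is Zariski open in the analytic set
$\Gb\cap(\PP^1\times\{x\}\times V)$. Its closure is therefore an irreducible
curve that maps bimeromorphically, hence isomorphically, onto $\PP^1$. This
gives $\gamma_x$. For $s\in H$ we have $s\cdot(t\cdot x)=t'\cdot x$, where $t'$
tends to $o$ together with $t$. So $s\cdot f(x)=f(x)$, and (1) is proved.

Let $d:=\dim V$. The variety $\Gb$ has dimension $d+1$, and
$\Gb\to\PP^1\times V$ is a modification. The points of $\PP^1\times V$ with a
fibre of positive dimension form an analytic set of dimension at most $d-1$.
Let $\Omega$ be the complement in $V_\reg$ of the projection of this set. Over
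the smooth space $\PP^1\times\Omega$ the modification is finite, so it is an
isomorphism. The graph of $f|_\Omega$ is the piece
$\Gb\cap(\{o\}\times\Omega\times V)$, and its closure is analytic. This
proves (2).

If $x$ is not fixed, $\gamma_x$ is not constant and has finite fibres. Since
$\C$ has no non-trivial finite subgroups, (3) follows.
\end{proof}

We call $f$ the \emph{limit map}. We first treat the additive group.

\begin{teo}\label{additive}
Let $H=\C$ act meromorphically on a compact complex space $A$. There are
invariant analytic subsets
\[
A=A_0\supset A_1\supset\cdots\supset A_m=A^H
\]
such that each $A_{i-1}-A_i$ is ruled by affine lines.
\end{teo}
\begin{proof}
Assume $A\neq A^H$. By the descending chain condition it is enough to find a
non-empty invariant Zariski open subset of $A$ that is disjoint from $A^H$ and
ruled by affine lines. The irreducible components of $A$ are invariant, as $H$
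is connected. Choose one, say $V$, that is not contained in $A^H$, and set
$d:=\dim V$.

For $x\in V-V^H$ consider the curve
\[
C_x:=\gamma_x(\PP^1)=H\cdot x\,\cup\,\{f(x)\}.
\]
It depends only on the orbit of $x$. Conversely it determines the orbit, since
$f(x)$ is its only fixed point. Let $R\subset V\times V$ be the projection of
the closed graph $\Gb$ of the action on $V$. By Proposition \ref{limit} (2) we
have $R_x=C_x$ for general $x$. So Theorem \ref{hir} (3) gives a meromorphic
map $q:V\mero C_1(V)$ with $q(x)=C_x$ for general $x$. Its image $Q$ is a
variety.

Choose a dense Zariski open set $V'\subset V_\reg$ with the following
properties: it contains no fixed point and meets no other component of $A$;
the map $q$ is holomorphic on it; and $q(x)=C_x\in Q_\reg$ for all $x\in V'$.
The union of the translates of $V'$ is Zariski open, because its complement is
an intersection of analytic sets. It has the same properties, because $q$ is
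invariant as a meromorphic map. So we may assume that $V'$ is invariant. The
non-empty fibres of $q|_{V'}$ are then exactly the orbits contained in $V'$.
In particular $\dim Q=d-1$.

Let $Y\to Q$ be a resolution that is an isomorphism over $Q_\reg$. By Theorem
\ref{hir} (1) there is a modification $M\to V$, with $M$ a manifold, which is
an isomorphism over $V'$ and on which $q$ induces a holomorphic map
$\pi:M\to Y$. The analytic set $\Delta:=M-V'$ has dimension at most $d-1$, so
it meets the general fibre of $\pi$ in a finite set. Thus the general fibre is
a smooth compact curve which, after deleting its finitely many points on
$\Delta$, becomes a single orbit. By Proposition \ref{limit} (3) this orbit is
biholomorphic to $\C$. Hence the general fibre is $\PP^1$ and it meets $\Delta$
in exactly one point.

Let $D$ be the union of the components of $\Delta$ that map onto $Y$. It is a
hypersurface and Lemma \ref{ruled} applies. Take $Y^0$ as in the lemma and
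disjoint from the images of the other components of $\Delta$. Then
\[
\pi^{-1}(Y^0)-D=V'\cap\pi^{-1}(Y^0)
\]
is ruled by affine lines. It is Zariski open in $A$, invariant, and free of
fixed points.
\end{proof}

Now let $H=\C^*$ act meromorphically on a manifold $X$. By Cartan's
linearization theorem for the circle group, every fixed point has a coordinate
polydisc on which the generator of the action is $\sum_j w_jz_j\,\partial_{z_j}$
with integer weights $w_j$. So the connected components of $X^H$ are manifolds,
and the weights are constant along each of them. Since $\Omega$ is connected,
$f(\Omega)$ lies in a single component $F$. We call $F$ the \emph{limit
component}.

\begin{lemma}\label{weights}
A component of $X^H$ is the limit component if and only if all the weights of
its normal bundle are positive.
\end{lemma}
\begin{proof}
If the normal weights are positive, $f$ maps each of the above polydiscs into
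the component. The polydisc meets $\Omega$, so the component is $F$.

Conversely, suppose that $F$ has a negative weight. Cover $F$ by finitely many
polydiscs. If $f(x)$ lies in one of them, then for small real $t>0$ the point
$t\cdot x$ stays in it, and its coordinates have the form $c_jt^{w_j}$. Those
of negative weight must vanish. Taking $t=1/l$ with $l\in\mathbb{N}$, we see
that $f^{-1}(F)$ is contained in a countable union of locally closed
submanifolds of positive codimension. This is impossible, since $f^{-1}(F)$
contains $\Omega$.
\end{proof}

\begin{teo}\label{multiplicative}
Let $\C^*$ act meromorphically on a manifold $X$ of dimension $n$, with limit
component $F$. Then $X\approx F\times\PP^{n-\dim F}$.
\end{teo}
\begin{proof}
We may assume $F\neq X$. Let $w_1,\dots,w_r$ be the normal weights of $F$. They
are positive, and we argue by induction on their sum.

Suppose $r\geq2$. Let $a$ be the least weight and $N_a$ the corresponding
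subbundle of the normal bundle. In the blow-up $X'$ of $X$ along $F$, the
manifold $F':=\PP(N_a)$ is a component of the fixed set. Its normal weights are
$a$, counted once, and the numbers $w_j-a$ with $w_j>a$. By Lemma \ref{weights}
it is the limit component of $X'$. The sum of the weights has dropped by
$(r-1)a$. So $X'\approx F'\times\PP^{n-\dim F'}$. Since $F'$ is a projective
bundle over $F$, the claim follows from Lemma \ref{similar} (1).

Suppose $r=1$. Near a point of $F$ we have coordinates $(y,z)$ with
$F=\{z=0\}$ and $f(y,z)=(y,0)$. So the meromorphic map $f:X\mero F$ is
holomorphic near $F$ and restricts to the identity on $F$. For $y\in F$ the
punctured disc $\{(y,z):z\neq0\}$ lies in a single orbit $O_y$, and every
$x\neq y$ with $f(x)=y$ belongs to $O_y$. The closure of $O_y$ is an
irreducible rational curve by Proposition \ref{limit} (1).

Let $M\to X$ be a modification by a manifold, isomorphic over $\Omega$ and near
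$F$, on which $f$ becomes a holomorphic map $\pi:M\to F$. For general $y$ the
fibre $\pi^{-1}(y)$ is a smooth curve with only finitely many points outside
$\Omega$. The rest of it maps injectively into $\overline{O_y}$. Therefore
$\pi^{-1}(y)$ is irreducible and rational. The hypersurface $F\subset M$ meets
each fibre in one point, so $X\approx M\approx F\times\PP^1$ by Lemma
\ref{ruled}.
\end{proof}

\section{Counting modulo affine lines}\label{counting}

Fix $n$. Let $\BB_n$ be the free abelian group on the $\approx$-classes of
manifolds of dimension $n$. For a manifold $Y$ of dimension at most $n$, let
$\cl{Y}\in\BB_n$ be the class of $Y\times\PP^{n-\dim Y}$. Every $\cl{Y}$ is an
element of the basis. By Lemma \ref{similar} (1), $Y\approx Y'$ implies
$\cl{Y}=\cl{Y'}$, and
\begin{equation}\label{bundle}
\cl{\PP(E)}=\cl{Y}
\end{equation}
for every vector bundle $E$ on $Y$ with $\dim\PP(E)\leq n$.

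\begin{teo}\label{beta}
One can attach to every piece $U$ of dimension at most $n$ an element
$\beta(U)\in\BB_n$ in such a way that:
\begin{enumerate}
\item isomorphic pieces have the same $\beta$;
\item $\beta(U)=\beta(A)+\beta(U-A)$ if $A$ is Zariski closed in $U$;
\item $\beta(Y)=\cl{Y}$ if $Y$ is a manifold;
\item $\beta(U)$ is an integral combination of classes $\cl{Y}$ with
$\dim Y\leq\dim U$. If the components of $\overline{U}$ are Moishezon, the
manifolds $Y$ can be taken Moishezon.
\end{enumerate}
\end{teo}
\begin{proof}
Set $\beta(\varnothing):=0$. Let $0\leq m\leq n$, and assume that $\beta$ has
been defined, and satisfies (1)--(4), for pieces of dimension less than $m$.

First let $U$ be a smooth connected piece of dimension $m$. By Theorem
\ref{hir} (1) it is isomorphic to a dense Zariski open subset of a manifold
$Y$. We claim that
\[
b(U):=\cl{Y}-\beta(Y-U)
\]
does not depend on $Y$. The class $\cl{Y}$ is a bimeromorphic invariant. To
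treat the second term, Theorem \ref{wf} allows us to assume that the second
choice $Y'$ is the blow-up of $Y$ along a manifold $C\subset Y-U$. Let
$D=\PP(N_C)$ be the exceptional divisor. The pieces $(Y'-U)-D$ and $(Y-U)-C$
are isomorphic. All the spaces in the next formula have dimension less than
$m$, so the inductive hypothesis and \eqref{bundle} give
\[
\beta(Y'-U)-\beta(Y-U)=\beta(D)-\beta(C)=\cl{\PP(N_C)}-\cl{C}=0.
\]
This proves the claim. If $U'\subset U$ is a dense Zariski open subset, we can
use the same $Y$ for both, and we get
\begin{equation}\label{shrink}
b(U)=b(U')+\beta(U-U').
\end{equation}

Now let $U$ be any piece of dimension at most $m$. Call a Zariski open set
$U^0\subset U$ \emph{admissible} if it is empty or smooth of pure dimension
$m$, and if $\dim(U-U^0)<m$. Admissible sets exist and the intersection of two
of them is admissible. If $U_1,\dots,U_l$ are the connected components of
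$U^0$, set
\[
\beta(U):=\beta(U-U^0)+\sum_{i=1}^l b(U_i).
\]
By \eqref{shrink} and by additivity in lower dimension, the right-hand side
does not change when $U^0$ is replaced by a smaller admissible set. So it is
independent of $U^0$. It agrees with the previous definition if $\dim U<m$.

Property (1) is clear, and (3) follows by taking $U^0=Y$. For (2), choose
$U^0$ so that each $U_i$ is either contained in $A$ or disjoint from it. Then
$U^0\cap A$ and $U^0-A$ are admissible for $A$ and $U-A$, and the formula
follows from additivity in lower dimension. Property (4) follows from the
construction, since subvarieties and modifications of Moishezon varieties are
Moishezon.
\end{proof}

\begin{lemma}\label{pbundle}
Let $E$ be a vector bundle of rank $2$ on a manifold $Y$ with $\dim Y<n$. Then
$\beta(\PP(E)|_S)=\beta(S)$ for every Zariski locally closed $S\subset Y$.
\end{lemma}
\begin{proof}
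Set $\delta_E(S):=\beta(\PP(E)|_S)-\beta(S)$. This is additive in $S$, and
$\delta_E(Y)=0$ by \eqref{bundle}. We argue by induction on $\dim S$, for all
$Y$ and $E$ at once. By additivity we may assume that $S$ is smooth and
connected. Let $\rho:Y'\to\overline{S}$ be a resolution that is an isomorphism
over $S$, and let $E':=\rho^*E$. Then
\[
\delta_E(S)=\delta_{E'}(\rho^{-1}(S))
=\delta_{E'}(Y')-\delta_{E'}(Y'-\rho^{-1}(S)).
\]
The first term on the right vanishes by \eqref{bundle} and the second by
induction.
\end{proof}

\begin{cor}\label{fixed}
If $H=\C$ acts meromorphically on a compact complex space $A$ of dimension at
most $n$, then $\beta(A)=\beta(A^H)$.
\end{cor}
\begin{proof}
For a piece of dimension at most $n$ that is ruled by affine lines, Lemma
\ref{pbundle} gives
\[
\beta(\PP(E)|_{Y^0}-\Sigma)=\beta(Y^0)-\beta(\Sigma)=0.
\]
Now apply Theorem \ref{additive} and the additivity of $\beta$.
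\end{proof}

\section{The zero set and the birational type}\label{zeros}

Let $X$ be a manifold of dimension $n$ in the class $\fuj$. Let $\mathfrak{n}$
be a nilpotent Lie algebra of holomorphic vector fields on $X$, for example
$\mathfrak{n}=\C v$. We denote by $Z$ the set of common zeros of
$\mathfrak{n}$ and we assume that it is not empty.

\begin{teo}\label{formula}
There is a union $Z_0$ of connected components of $Z$ such that
\[
\cl{X}=\beta(Z_0)\qquad\text{in }\BB_n.
\]
\end{teo}
\begin{proof}
Let $N\subset\Aut^0(X)$ be the connected subgroup with Lie algebra
$\mathfrak{n}$. It acts on $\Alb X$ by translations, and it fixes the image of
any point of $Z$. So it acts trivially on $\Alb X$, and it is contained in the
group $L$ of Theorem \ref{fujiki}. Let $G$ be its Zariski closure in $L$.

Let $\Gb_L\subset L^*\times X\times X$ be the closure of the graph of the
action. The stabilizer of $z\in X$ is the intersection of $L$ with the analytic
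set $\{g\in L^*:(g,z,z)\in\Gb_L\}$, so it is algebraic by Chow's theorem. Hence
$X^G=X^N=Z$. Moreover every algebraic subgroup of $L$ isomorphic to $\C$ or
$\C^*$ acts meromorphically on $X$. To see this, pull back $\Gb_L$ to the
normalization $\PP^1$ of its closure in $L^*$.

The group $G$ is connected and nilpotent. Therefore
\[
G=T_1\times\cdots\times T_r\times U,
\]
where $T_i\cong\C^*$ and $U$ is unipotent. Set $F_0:=X$, and define $F_i$
inductively as the limit component for the action of $T_i$ on $F_{i-1}$. Each
$F_i$ is $G$-invariant, since $G$ is connected and $T_i$ is central. The
manifold $F:=F_r$ is a connected component of the fixed set of
$T_1\times\cdots\times T_r$. Theorem \ref{multiplicative} and Lemma
\ref{similar} (1) give
\[
\cl{X}=\cl{F_1}=\cdots=\cl{F}=\beta(F).
\]

Choose normal algebraic subgroups
$\{1\}=U_0\subset U_1\subset\cdots\subset U_s=U$ of $U$ with $\dim U_j=j$.
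Choose algebraic subgroups $H_j\cong\C$ with $U_j=H_jU_{j-1}$. The analytic set
$F^{U_{j-1}}$ is invariant under $H_j$, and its $H_j$-fixed set is $F^{U_j}$.
By Corollary \ref{fixed}
\[
\beta(F)=\beta(F^{U_1})=\cdots=\beta(F^U).
\]
Finally $Z_0:=F^U=Z\cap F$ is open and closed in $Z$.
\end{proof}

Theorems \ref{main1} and \ref{main2} are special cases of the next statement.

\begin{teo}\label{general}
Let $k:=\dim Z$. There is a manifold $W$ of dimension $k$ such that
$X\approx W\times\PP^{n-k}$. Assume moreover that $X$ is Moishezon, or that the
irreducible components of $Z$ are Moishezon, which is automatic for $k\leq1$.
Then $W$ can be taken projective, and $X$ is bimeromorphic to
$W\times\PP^{n-k}$.
\end{teo}
\begin{proof}
By Theorem \ref{formula} and Theorem \ref{beta} (4) there are manifolds $Y_i$
of dimension at most $k$ and integers $m_i$ such that
\[
\cl{X}=\sum_i m_i\cl{Y_i}.
\]
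The group $\BB_n$ is free, and $\cl{X}$ and the $\cl{Y_i}$ are elements of its
basis. So $\cl{X}=\cl{Y_i}$ for some $i$. The first assertion holds with
$W:=Y_i\times\PP^{k-\dim Y_i}$.

If $X$ is Moishezon, so are the components of $Z$. Thus under either assumption
we can take the $Y_i$ to be Moishezon. Then $W\times\PP^{n-k}$ is Moishezon,
and it is bimeromorphic to $X$ by Lemma \ref{similar} (2). It remains to
replace $W$ by a projective modification.
\end{proof}

\begin{cor}
Let $X$ be a projective manifold with a holomorphic vector field whose zero set
$Z$ is not empty.
\begin{enumerate}
\item If $X$ is rationally connected and $\dim Z\leq2$, then $X$ is rational.
\item If $Z$, with its reduced structure, is smooth, then $X$ is birational to
the product of a component of $Z$ and a projective space.
\end{enumerate}
\end{cor}
\begin{proof}
In case (1) the manifold $W$ of Theorem \ref{main1} is dominated by $X$. So it
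is rationally connected of dimension at most $2$, hence rational. In case (2)
Theorem \ref{formula} writes $\cl{X}$ as the sum of the classes $\cl{Z_j}$ of
the components $Z_j$ of $Z_0$. This sum must consist of a single term, and we
conclude by Lemma \ref{similar} (2).
\end{proof}

\begin{remark}\label{sharp}
A generic linear vector field on $\PP^{n-k}$ induces a vector field on
$W\times\PP^{n-k}$ whose zero set has dimension $k$. Taking $W$ not uniruled we
see that the exponent in Theorem \ref{main1} cannot be increased. We also get a
converse. A projective manifold of dimension $n$ is birational to a product
with $\PP^r$ if and only if one of its smooth projective models carries a
vector field with non-empty zero set of dimension at most $n-r$.
\end{remark}

\begin{remark}\label{singular}
The theorems fail for singular varieties. Let $\C$ act by translation of the
variable on the space $\PP^e$ of non-zero polynomials of degree at most $e$,
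taken up to scalars. There is exactly one fixed point. The monic polynomials of
degree $e$ form an invariant open set $\C\times\C^{e-1}$, on which $\C$ acts by
translating the first factor. If $S\subset\C^{e-1}$ is any irreducible affine
algebraic set, the closure of $\C\times S$ has a single fixed point and is
birational to $S\times\PP^1$. Corollary \ref{fixed} still applies to this
variety. What fails is property (3) of Theorem \ref{beta}, which needs
smoothness.
\end{remark}

\begin{remark}
For a general K\"ahler manifold the relation $\approx$ in Theorem \ref{general}
cannot be replaced by bimeromorphic equivalence. Let $Y$ be a complex torus of
positive dimension without divisors, and let $\Lambda$ be a line bundle of
infinite order on $Y$. The fibrewise Euler field on
$X:=\PP(\Lambda\oplus\OO)$ has $k=n-1$. The sections of a line bundle on $X$
form a space $\bigoplus_{j=0}^l H^0(Y,\Lambda^j\otimes\Lambda')$, for some line
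bundle $\Lambda'$ on $Y$, and this space has dimension at most one. So $X$ has
no non-constant meromorphic functions, and it is not bimeromorphic to any
product $W\times\PP^1$.
\end{remark}

\begin{remark}
Our proof does not exhibit the birational map $X\mero W\times\PP^{n-k}$, and in
particular it does not relate the first projection to the limit map. It would
be interesting to know whether the general fibre of the limit map of a
unipotent flow on a projective manifold is always rational. Theorem \ref{main2}
shows that it is when the flow has only one fixed point.
\end{remark}

\end{document}
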